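\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\def\r{{\mathbb R}}
\def\d{{\textnormal d}}
\def\i{{\textnormal i}}
\def\sx{{\mathsf x}}
\def\sfp{{\mathsf p}}
\def\Q{{\mathsf Q}}
\def\fn{{\mathfrak n}}
\def\calA{\mathcal A}
\def\calD{\mathcal D}
\def\calN{\mathcal N}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\fp}{fp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
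\numberwithin{equation}{section}

\title[The Airy formula for circular quivers]{Dual representations and the Airy formula\\ for all circular quiver matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fredholm determinant; Airy function; non-self-adjoint operator; dual representation; Chern--Simons matrix model}

\begin{document}
\begin{abstract}
We prove the Airy formula for the three-sphere partition functions of $U(N)$ circular quiver Chern--Simons-matter theories, for arbitrary levels adding up to zero, arbitrary fundamental matter and real R-charges. In general these are oscillatory integrals, and the underlying operator is not self-adjoint. The relative error is exponentially small in $\sqrt N$. We give closed formulas for the scale and the shift in the Airy function, for a phase linear in $N$, and for the modulus of the prefactor. The proof has a parallel in the dual representation of Laplace transforms of L\'evy processes due to Kuznetsov and Wang: we use one dual representation for each direction of the phase plane, and glue them together with exponential weights.
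\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A family of matrix integrals from supersymmetric gauge theory is believed to be described, to all orders in the size of the matrices, by a single Airy function. Take real numbers $k_1,\dots,k_n$ with zero sum, integers $\mathfrak f_a\ge0$ and numbers $\zeta_a\in(-1,1)$, and suppose that some $k_a$ or some $\mathfrak f_a$ is not zero. With $\lambda_{n+1,j}=\lambda_{1,j}$, let
\begin{equation}\label{eq:Z}
Z(N)=\frac1{(N!)^n}\int_{\r^{nN}}\prod_{a=1}^n\Bigg[
\frac{\prod_{j<l}\big(2\sinh\frac{\lambda_{a,j}-\lambda_{a,l}}2\big)^2}
{\prod_{j,l}2\cosh\frac{\lambda_{a,j}-\lambda_{a+1,l}-\i\pi\zeta_a}2}
\prod_{j=1}^N\frac{e^{\i k_a\lambda_{a,j}^2/4\pi}}{\big(2\cosh\frac{\lambda_{a,j}}2\big)^{\mathfrak f_a}}
\frac{\d\lambda_{a,j}}{2\pi}\Bigg]
\end{equation}
(see Section \ref{sec:quiver} for the sense in which this converges). By localization \cite{KWY,Nosaka}, $Z(N)$ is the partition function on $S^3$ of the $U(N)^n$ circular quiver theory with Chern--Simons levels $k_a$, with $\mathfrak f_a$ fundamental hypermultiplets at the node $a$, and with R-charges determined by the $\zeta_a$. The expected formula, usually written without the phase $\theta$, is
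\begin{equation}\label{eq:Airy}
Z(N)=e^{A+\i\theta N}\,C^{-1/3}\Ai\big(C^{-1/3}(N-B)\big)\big(1+O(e^{-c\sqrt N})\big),\qquad N\to\infty .
\end{equation}

The leading term, $-\log|Z(N)|\sim\frac23C^{-1/2}N^{3/2}$, was obtained from a saddle point ansatz in \cite{HKPT}, and its coefficient was expressed through the area of a polygon in \cite{GHP}. The Airy function was found in \cite{FHM} for the ABJM model, which has two nodes. Mari\~no and Putrov \cite{MP} wrote the generating function of \eqref{eq:Z} as a Fredholm determinant $\det(1+e^\mu\rho)$, and their semiclassical analysis is the origin of \eqref{eq:Airy} for general circular quivers. The statement is now part of the so-called Airy conjecture; see \cite{Tale}, and \cite{BGGPS,HKP,KN} for recent derivations at a physical level of rigour. The constant $A$ is the least accessible one. It was conjectured for the ABJM model in \cite{Hanada}, and for quivers with two non-zero levels in \cite{MN,Nosaka,KNP}; see also \cite{Hong}. The rigorous results on related operators in \cite{KM,LST} establish the trace class property and the leading Weyl law, and they concern positive operators.

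Positivity is a special feature of the simplest quivers. In general $\rho$ is a product of many non-commuting factors, its eigenvalues are complex, and it is not even evident that $Z(N)\ne0$. This leaves three questions.
\begin{itemize}
\item[(i)] Is \eqref{eq:Airy} true for every circular quiver, at fixed levels?
\item[(ii)] What are the constants, and how do they depend on the order of the nodes?
\item[(iii)] What can take the place of positivity in a proof?
\end{itemize}

We answer (i) in the affirmative. Theorem \ref{thm:main} and Corollary \ref{cor:Airy} treat a general class of cyclic products, and Proposition \ref{prop:quiver} specializes them to \eqref{eq:Z}. They also answer (ii): $C$, $\theta$, $B$ and $\re A$ are explicit in terms of the sides and vertices of a polygon. For instance, if $\mathfrak f_a=\zeta_a=0$ and the numbers $q_a=k_1+\dots+k_a$ are distinct, then
\begin{equation}\label{eq:generic}
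\re A=\frac12\sum_{a=1}^nA_{\rm ABJM}\Big(\sum_{b=1}^n|q_a-q_b|\Big),
\end{equation}
where $A_{\rm ABJM}(k)$ is the constant of the ABJM model at level $k$. We are not aware of an earlier formula for $\re A$ for general levels, even a conjectural one.

Our answer to (iii) has a parallel in an idea of Kuznetsov and Wang \cite{KW}, who generalized an identity of Bryc and Wang \cite{BW}. They observed that an alternating product of transition operators and exponential weights can be read in two unitarily equivalent ways, and that the Laplace coefficients in one reading are the time increments in the other. We use an analogous reading for each ray of the phase plane. Far along the ray, the factors transversal to it are pure exponential weights. Their coefficients become time increments of an evolution which can be solved explicitly (Lemma \ref{lem:g}). We then glue these solutions in a space with exponential weights, and the condition that the weights close up around the polygon determines $\theta$. The determinant and its polygon are taken from \cite{MP}. Exponential weights in phase space are a classical tool for non-self-adjoint operators \cite{MS}, and the proof of Lemma \ref{lem:kernel} is a form of the Combes--Thomas argument \cite{CT}.

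Finally, we point out what is not done here. We do not evaluate the constant phase $\im A$, and we do not treat real masses (imaginary $\zeta_a$) or squashed spheres.

\section{Cyclic products and their dual representations: a framework}\label{sec:frame}

On $L^2(\r)$, with inner product antilinear in the first argument, let $\sx$ be multiplication by $x$ and $\sfp=-\i\,\d/\d x$. To a vector $u=(u',u'')\in\r^2$ we attach the self-adjoint operator $\hat u=u'\sx+u''\sfp$. Then $[\hat u,\hat v]=\i\,u\wedge v$, where $u\wedge v=u'v''-u''v'$.

\begin{assumption}\label{assump}
The vectors $u_1,\dots,u_r$ are non-zero and span $\r^2$, and $\zeta_1,\dots,\zeta_r\in(-1,1)$.
\end{assumption}

We extend these data $r$-periodically to $j\in\mathbb Z$ and set
\[
V_j(y)=\log(2\cosh y)-\zeta_jy,\qquad f_j=e^{-V_j(\hat u_j)},\qquad \rho=f_1f_2\cdots f_r .
\]
Some two consecutive vectors are not parallel. The product of the corresponding factors is unitarily equivalent to $F(\sx)G(\sfp)$ with exponentially decaying $F$ and $G$. Hence $\rho$ is of trace class \cite[Chapter 4]{Simon}, and we can define $\Xi$ and $Z(N)$ by
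\[
\Xi(\mu)=\det(1+e^\mu\rho)=\sum_{N\ge0}Z(N)e^{N\mu}.
\]

\begin{remark}\label{rem:dual}
Every rotation of the plane is implemented by a unitary operator, a fractional power of the Fourier transform \cite[Chapter 4]{Folland}. Thus $\rho$ has one representation for each choice of the horizontal axis, in which the factors with horizontal $u_j$ are multiplication operators. We call these its dual representations, and we pass between them without changing notation. Rotation by a right angle gives the duality of \cite[Section 3.1]{KW}, see Section \ref{sec:Levy}.
\end{remark}

We now introduce the geometric data. For $z\in\r^2$ let
\[
H_j(z)=|u_j\cdot z|-\zeta_j\,u_j\cdot z,\qquad H=H_1+\dots+H_r,\qquad \Pi=\{z:H(z)\le1\}.
\]
The set $\Pi$ is a convex polygon whose vertices lie on the lines $u_j\cdot z=0$. For $\sigma\in\{\pm1\}^r$, extended periodically, put
\[
h_j^\sigma=(\sigma_j-\zeta_j)u_j,\qquad h^\sigma=\sum_{j=1}^rh_j^\sigma,\qquad
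\gamma_j^\sigma=\frac12\sum_{j<l<l'\le j+r}h_l^\sigma\wedge h_{l'}^\sigma,\qquad \gamma^\sigma=\gamma_0^\sigma .
\]
We label each side of $\Pi$ by the signs $\sigma_j$ of $u_j\cdot z$ on it, so that $H_j(z)=h_j^\sigma\cdot z$ there. Sums over $\sigma$ run over the sides, unless stated otherwise. Let $S^\sigma$ be the area of the triangle spanned by the side $\sigma$ and the origin. If this side runs clockwise from $v$ to $v'$ and $h^\sigma=(a,b)$, then
\begin{equation}\label{eq:side}
v'-v=2S^\sigma(b,-a).
\end{equation}
For a vertex $v$ let $I_v=\{1\le j\le r:u_j\cdot v=0\}$, and for $j\in I_v$ let
\[
\kappa_{vj}=\frac2\pi|u_j\wedge h^\sigma|,\qquad s_{vj}=\sum_{l=1}^{j}H_l(v)\in[0,1],
\]
where $\sigma$ is either of the two sides at $v$. Define
\begin{gather}
C=\frac1{2\pi}\sum_\sigma S^\sigma,\qquad \theta=\frac{\sum_\sigma S^\sigma\gamma^\sigma}{\sum_\sigma S^\sigma},\label{eq:C}\\
B=\frac{\pi^2C}3-\frac1{2\pi}\sum_\sigma S^\sigma(\gamma^\sigma-\theta)^2
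+\sum_v\sum_{j\in I_v}\Big[\frac{\kappa_{vj}}4\Big(s_{vj}^2-s_{vj}+\frac16\Big)-\frac1{12\kappa_{vj}}\Big].\label{eq:B}
\end{gather}
Throughout, $\pv\int$ is the average of the integrals over two horizontal lines, one just above and one just below $\r$. Let
\[
\calA(\kappa,\kappa',s)=\frac1{16}\pv\int\frac{\cosh((s-\frac12)\xi)}{\sinh(\xi/2)\sinh(\xi/\kappa)\sinh(\xi/\kappa')}\frac{\d\xi}\xi .
\]

\begin{theorem}\label{thm:main}
Under Assumption \ref{assump} there is $A\in\mathbb C$ with the following property. For every $\eta\in(0,\pi)$ there is $c>0$ such that
\begin{equation}\label{eq:main}
\Xi(\nu-\i\theta)=\exp\Big(\frac C3\nu^3+B\nu+A+O(e^{-c\re\nu})\Big)
\end{equation}
as $\re\nu\to+\infty$, uniformly in $|\im\nu|\le\pi-\eta$. Moreover,
\begin{equation}\label{eq:A}
\re A=\sum_v\sum_{j,l\in I_v}\calA\big(\kappa_{vj},\kappa_{vl},|s_{vj}-s_{vl}|\big).
\end{equation}
\end{theorem}

The proof occupies Sections \ref{sec:loc} and \ref{sec:const}. We first draw its consequences.

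\begin{corollary}\label{cor:Airy}
Under Assumption \ref{assump}, formula \eqref{eq:Airy} holds with the above constants. In particular $Z(N)\ne0$ for large $N$. The operator $\rho$ has infinitely many non-zero eigenvalues, and their arguments converge to $\theta$ modulo $2\pi$.
\end{corollary}

\begin{proof}
The last sentence holds because, by \eqref{eq:main}, $\Xi$ is not a polynomial in $e^\mu$ and has no zeros far out in any of the half-strips. Let $P(\nu)=C\nu^3/3+B\nu+A$, so that
\[
\re P(m+\i y)=\re P(m)-Cmy^2 .
\]
By \eqref{eq:main} and periodicity, the function $\Xi(\nu-\i\theta)\exp(-P(\nu-\i\pi)+C\pi^2\nu/2)$ is bounded on the boundary of the half-strip $\re\nu\ge0$, $|\im\nu-\pi|\le\pi/4$. The width is $\pi/2$ and $\log|\Xi(\mu)|\le e^{\re\mu}\|\rho\|_1$, so the Phragm\'en--Lindel\"of principle shows that it is bounded inside. Hence $\Xi(\nu-\i\theta)=O(e^{\re P(m)-C\pi^2m/2})$ there, where $m=\re\nu$. Cauchy's formula with $m=\sqrt{(N-B)/C}$ now gives
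\[
e^{-\i\theta N}Z(N)=\frac1{2\pi}\int_\r e^{P(m+\i y)-N(m+\i y)}\d y+O\big(e^{\re P(m)-Nm-cm}\big).
\]
The first term equals $e^AC^{-1/3}\Ai(C^{-1/3}(N-B))$, and its modulus is of exact order $m^{-1/2}e^{\re P(m)-Nm}$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Circular quivers}\label{sec:quiver}

We define \eqref{eq:Z} by inserting the factor $\exp(-\varepsilon\sum_j\lambda_{1,j}^2)$, which makes it absolutely convergent, and letting $\varepsilon\downarrow0$. Recall that $q_a=k_1+\dots+k_a$.

\begin{proposition}\label{prop:quiver}
The integral \eqref{eq:Z} satisfies \eqref{eq:Airy}. The constants are given by \eqref{eq:C}, \eqref{eq:B} and \eqref{eq:A} for the following sequence: for $a=1,\dots,n$ in turn, list $\mathfrak f_a$ copies of the vector $(1/2,0)$ with parameter $0$, and then the vector $(-q_a/2,\pi)$ with parameter $\zeta_a$.
\end{proposition}

\begin{proof}
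We follow the reduction in \cite{MP,Nosaka}. The operator $F_a(\sfp)=e^{\pi\zeta_a\sfp}/(2\cosh\pi\sfp)$ has kernel $1/(4\pi\cosh\frac{x-y-\i\pi\zeta_a}2)$. By Cauchy's determinant formula and Andr\'eief's identity, the regularized integral is the coefficient of $e^{N\mu}$ in $\det(1+e^\mu e^{-\varepsilon\sx^2}\rho)$, where
\[
\rho=\prod_{a=1}^n\frac{e^{\i k_a\sx^2/4\pi}}{(2\cosh\frac\sx2)^{\mathfrak f_a}}F_a(\sfp)
=\prod_{a=1}^n\frac1{(2\cosh\frac\sx2)^{\mathfrak f_a}}F_a\Big(\sfp-\frac{q_a\sx}{2\pi}\Big).
\]
The listed vectors span the plane. Since $e^{-\varepsilon\sx^2}\rho\to\rho$ in trace norm, Corollary \ref{cor:Airy} applies.
\end{proof}

Suppose that $\mathfrak f_a=\zeta_a=0$ and that the $q_a$ are distinct. Each $a$ then gives two opposite vertices with $I_v=\{a\}$ and $\kappa_{va}=\sum_b|q_a-q_b|$. For levels $(k,-k)$ with $k>0$ we get $A_{\rm ABJM}(k)=4\calA(k,k,0)$, and \eqref{eq:generic} follows. The phase $\theta$ is already present for three nodes. For levels $(1,1,-2)$ we find
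\[
C=\frac5{9\pi^2},\qquad\theta=\frac\pi{10},\qquad B=\frac{29}{270},\qquad
\re A=A_{\rm ABJM}(3)+\frac12A_{\rm ABJM}(2).
\]

\subsection{L\'evy processes}\label{sec:Levy}

Let $k>0$, and let $X$ and $Y$ be the L\'evy processes with characteristic exponents $\Phi(y)=\log\cosh(\pi ky)$ and $\Psi(x)=\log\cosh(x/2)$. Take integers $0=s_0<\dots<s_n=\mathfrak s$ and $0=t_0<\dots<t_n=\mathfrak t$, write $\Delta s_l=s_{l+1}-s_l$ and $\Delta t_l=t_{l+1}-t_l$, and let
\[
\rho f(x)=2^{-\mathfrak s-\mathfrak t}\,\mathbb E\Big[e^{-\sum_{l=0}^{n-1}\Delta t_l\Psi(X_{s_l})}f(X_{\mathfrak s})\,\Big|\,X_0=x\Big].
\]
By \cite[Section 3.1]{KW}, the Fourier transform turns $\rho$ into the analogous operator for $Y$, with times and coefficients exchanged. In our notation, $\rho$ is made of $\Delta t_l$ copies of $(1/2,0)$ followed by $\Delta s_l$ copies of $(0,\pi k)$, for $l=0,\dots,n-1$. These operators describe the circular quivers with $\mathcal N=4$ supersymmetry, with the nodes in any order \cite{MN}. Theorem \ref{thm:main} gives $C=2/(\pi^2k\mathfrak s\mathfrak t)$, $\theta=0$ and
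\[
\re A=2\sum_{l,l'=0}^{n-1}\Big[\Delta t_l\Delta t_{l'}\,\calA\Big(k\mathfrak s,k\mathfrak s,\frac{|s_l-s_{l'}|}{\mathfrak s}\Big)
+\Delta s_l\Delta s_{l'}\,\calA\Big(k\mathfrak t,k\mathfrak t,\frac{|t_{l+1}-t_{l'+1}|}{\mathfrak t}\Big)\Big].
\]
Each of the two dual representations contributes a quadratic form in its Laplace coefficients, with a kernel depending on its time indices.

\section{Localization in phase space}\label{sec:loc}

From now on we fix $\eta$, write $\mu=\nu-\i\theta$ with $|\im\nu|\le\pi-\eta$, and assume that $m=\re\nu$ is large. We treat all the data $tu_1,\dots,tu_r$ with $0<t\le1$ at once and suppress $t$ in the notation. Thus $H(z)\asymp t|z|$, the areas $S^\sigma$ are proportional to $t^{-2}$, and $\gamma_j^\sigma$, $\theta$, $\kappa_{vj}$ are proportional to $t^2$. The small constants $c>0$, the large constants $M$, the constants in $O(\cdot)$ and $\lesssim$, and the threshold for $m$ are independent of $t$, of $\nu$ and of the points of the plane. We fix $\epsilon_0>0$ such that $\epsilon_0\sum_{j=1}^r|u_j|\le\eta/4$ for $t=1$.

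\subsection{Coherent states and a linear system}

For $z=(z_1,z_2)$ let $\phi_z(y)=\pi^{-1/4}e^{\i z_2y-(y-z_1)^2/2}$ and $\tilde\psi(z)=\la\phi_z,\psi\ra$. The operators of Remark \ref{rem:dual} act on $\phi_z$ by rotating $z$, up to a phase. We use the standard facts \cite[Chapter 1]{Folland}
\begin{equation}\label{eq:coh}
\begin{gathered}
\la\chi,\psi\ra=\frac1{2\pi}\int\overline{\tilde\chi}\,\tilde\psi\,\d z,\qquad
\Tr T=\frac1{2\pi}\int\la\phi_z,T\phi_z\ra\,\d z,\\
|\la\phi_z,\phi_w\ra|=e^{-|z-w|^2/4},\qquad
e^{\hat u}\phi_z=e^{u\cdot z+|u|^2/2}\phi_{z+u}\ \text{ up to a phase}.
\end{gathered}
\end{equation}
The first one also holds when $\chi=\phi_w$ and $\psi$ has exponential growth, meaning that $e^{-M|y|}\psi\in L^2$ for some $M$. If $u_j$ is horizontal, moving the contour of integration by $\pm\i\epsilon_0$ gives
\begin{equation}\label{eq:f}
|\la\phi_z,f_j\phi_w\ra|\lesssim\exp\big(-H_j(w)-\tfrac18(z_1-w_1)^2-\epsilon_0|z_2-w_2|\big).
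\end{equation}
Let $\rho_j=f_{j+1}\cdots f_{j+r}$. Composing the kernels \eqref{eq:f} and using $H_l(z)\ge cH_l(w)-cM|z-w|$ with a small $c$, we get
\begin{equation}\label{eq:rho}
\|\rho_j\phi_w\|\le\int|\la\phi_z,\rho_j\phi_w\ra|\,\d z\lesssim e^{-cH(w)}.
\end{equation}

The inverse $E_j=f_j^{-1}=e^{(1-\zeta_j)\hat u_j}+e^{-(1+\zeta_j)\hat u_j}$ moves coherent states by a bounded distance, so it is compatible with any Lipschitz weight. We therefore consider families $\psi=(\psi_j)_{j\in\mathbb Z}$ with $\psi_{j+r}=-e^\mu\psi_j$, and the operator
\[
(\calD\psi)_j=E_j\psi_{j-1}-\psi_j,\qquad\psi_{j-1}\in\operatorname{Dom}E_j .
\]
Let $[\chi]_j$ be the family with $j$-th entry $\chi$ which vanishes in the other residue classes modulo $r$. If $\Xi(\mu)\ne0$, then $\calD$ is invertible, and the solution of $\calD\psi=[\chi]_j$ satisfies
\begin{equation}\label{eq:solution}
\psi_j=-\calN_j\chi,\qquad\psi_{j-1}=f_j(1-\calN_j)\chi,\qquad\text{where}\quad\calN_j=e^\mu\rho_j(1+e^\mu\rho_j)^{-1}.
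\end{equation}

\subsection{The dual representation along a ray}\label{sec:ray}

Fix $\omega\in\partial\Pi$ and rotate the plane so that $\omega=(0,1/b)$ with $b>0$. Then $b\asymp t$. We write $z=(x,p)$ and $I=\{j\in\mathbb Z:u_j\cdot\omega=0\}$. This set is empty unless $\omega$ is a vertex.
\begin{itemize}
\item For $j\notin I$ we have $H_j(z)=h_j\cdot z$ near $\omega$, with $h_j=(a_j,\beta_j)$ and $\beta_j>0$. We put $U_j=0$ and $E_j^\omega=e^{\hat h_j}$.
\item For $j\in I$ we have $V_j(u_j\cdot z)=U_j(x)+a_jx$, with $U_j(x)=\log(2\cosh\alpha_jx)$ and $\alpha_j=|u_j|$. We put $\beta_j=0$ and $E_j^\omega=E_j$.
\end{itemize}
Let $W_j(x)=U_j(x)+a_jx$ and $W=W_1+\dots+W_r$. The coefficients $\beta_j$ define times $\tau_j$ by $\tau_0=0$ and $\tau_j-\tau_{j-1}=\beta_j$, and $\tau_r=b$. The equation $E_j^\omega\psi_{j-1}=\psi_j$ reads
\[
\psi_j(x+\i\beta_j)=e^{W_j(x+\i\beta_j/2)}\psi_{j-1}(x).
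\]
Let $\sigma^\pm$ be the side on which one leaves $\omega$ in the direction $\pm x>0$, and write $h^{\sigma^\pm}=(a^\pm,b)$.

\begin{lemma}\label{lem:g}
There are functions $g_j$, analytic in $-\epsilon_0\le\im x\le\beta_j+\epsilon_0$ and with real parts of at most linear growth there, such that
\begin{equation}\label{eq:rec}
g_j(x+\i\beta_j)-g_{j-1}(x)=W_j(x+\i\beta_j/2),\qquad g_{j+r}=g_j-\i\theta,
\end{equation}
and $g_j'=-\i W/b+O(1)$ for $|\im x|\le\epsilon_0$. There are polynomials $g_j^\pm$ which satisfy \eqref{eq:rec} with $U_j$ replaced by $\pm\alpha_jx$ for $j\in I$, such that
\begin{equation}\label{eq:gpm}
\i b\,(g_j^\pm)'(x)=a^\pm x+\i(\theta-\gamma_j^{\sigma^\pm}),
\end{equation}
and $\re(g_j-g_j^\pm)=O(1)$ and $(g_j-g_j^\pm)'=O(t^{-1}e^{-ct|x|})$ for $\pm x\ge0$. The last bound also holds for the second derivative.
\end{lemma}

\begin{proof}
For $l\in I$ we have
\[
U_l(x)=\frac1{2\pi}\pv\int U_l^\sharp(\xi)e^{\i\xi x}\d\xi,\qquad U_l^\sharp(\xi)=-\frac\pi{\xi\sinh(\pi\xi/2\alpha_l)},
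\]
since both sides have the same second derivative and the same asymptotes. Put $g_j=g_j^{(0)}+g_j^{(1)}$, where $a=a_1+\dots+a_r$ and
\[
g_j^{(0)}(x)=\sum_{\substack{l\in I\\j-r<l\le j}}\frac1{2\pi}\pv\int U_l^\sharp(\xi)\frac{e^{(\tau_j-\tau_l)\xi}}{1-e^{b\xi}}e^{\i\xi x}\d\xi,\qquad
g_j^{(1)}(x)=-\frac{\i ax^2}{2b}+\lambda_jx+\i\lambda_j' .
\]
The integrals converge in the stated strip, because $\beta_j\le\tau_j-\tau_l\le b$. The functions $g_j^{(0)}$ are periodic in $j$ and solve the recursion with $U_j$ in place of $W_j$. The polynomials $g_j^{(1)}$ solve it with $a_jx$ in place of $W_j$ if
\[
\lambda_j-\lambda_{j-1}=a_j-\frac{a\beta_j}b,\qquad
\lambda_j'-\lambda_{j-1}'=\frac{a_j\beta_j}2-\frac{a\beta_j^2}{2b}-\lambda_j\beta_j .
\]
Take $\lambda_0'=0$. Exactly one $\lambda_0$ gives $\lambda_r'=-\theta$, and it is real and $O(t)$. This proves \eqref{eq:rec}.

The transform of $\i(g_j^{(0)})'$ is $\sum_lU_l^\sharp G_{\tau_j-\tau_l}$, where
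\begin{equation}\label{eq:G}
G_\tau(\xi)=\frac{\xi e^{\tau\xi}}{e^{b\xi}-1},\qquad0\le\tau\le b,
\end{equation}
and $(G_\tau(\xi)-1/b)/\xi$ is uniformly bounded on $|\im\xi|\le\pi/b$. Moving the contours to $\im\xi=\pm ct$, we see that for $\pm\re x\ge0$ and $|\im x|\le\epsilon_0$ the function $g_j'+\i W/b$ equals a constant of size $O(t)$ plus $O(te^{-ct|\re x|})$. The same move in $g_j^{(0)}$ picks up half of the residue at $0$, and adding $g_j^{(1)}$ to this contribution defines $g_j^\pm$. Then $g_j-g_j^\pm\to0$ as $\re x\to\pm\infty$ in the whole strip. The estimates follow, since $W$ is real on $\r$ and $W-a^\pm x=O(e^{-ct|x|})$.

The quadratic polynomials $g_j^\pm$ inherit the recursion. Summing it over a period gives
\[
g_j^\pm(x+\i b)-\i\theta-g_j^\pm(x)=a^\pm(x+\i b/2)-\i\gamma_j^{\sigma^\pm},
\]
which is \eqref{eq:gpm}. The coefficient of $x^2$ in $g_j^\pm$ is imaginary, so the real parts grow at most linearly.
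\end{proof}

\begin{lemma}\label{lem:kernel}
There is $\epsilon\in(0,\epsilon_0)$, independent of $\omega$ and $t$, such that for all $F$ analytic and bounded by $1$ in $|\im p|\le\epsilon_0$,
\[
|\la\phi_z,e^{g_l}F(\sfp)e^{-g_j}\phi_w\ra|\lesssim\exp\big(\re g_l(z_1)-\re g_j(w_1)-\epsilon|z-w|\big).
\]
\end{lemma}

\begin{proof}
Let $\xi_w=w_2+W(w_1)/b$ and $\chi=e^{g_j(w_1)-g_j}\phi_w$. On $\r$ we have $\re g_j'=O(1)$, and in the strip $|\im y|\le\epsilon_0$ we have $g_j'(y)=-\i W(w_1)/b+O(1+|y-w_1|)$. Hence $|\chi(y)e^{-\i\xi_wy}|\lesssim e^{-(\re y-w_1)^2/4}$ in this strip, and so
\begin{equation}\label{eq:localized}
\|e^{\pm\epsilon_0(\sx-w_1)}\chi\|\lesssim1,\qquad\|e^{\pm\epsilon_0(\sfp-\xi_w)}\chi\|\lesssim1 .
\end{equation}
The same holds, with $z$ in place of $w$, for $\overline{e^{g_l-g_l(z_1)}}\phi_z$. Now $F(\sfp)$ commutes with $e^{\pm\epsilon_0\sfp}$, and $e^{\pm\epsilon_0\sx}F(\sfp)e^{\mp\epsilon_0\sx}=F(\sfp\pm\i\epsilon_0)$ has norm at most $1$. This gives the claim with $\epsilon_0\max(|z_1-w_1|,|\xi_z-\xi_w|)$ in place of $\epsilon|z-w|$. That suffices, as $W/b$ is uniformly Lipschitz.
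\end{proof}

Let $\fn(s)=1/(1+e^s)$. For given $j$ and $w$, define a family $\psi^\omega$ by
\begin{equation}\label{eq:model}
\psi_l^\omega=-e^{g_l}\,e^{(\tau_l-\tau_j)\sfp}\,\fn(b\sfp-\nu)\,e^{-g_j}\phi_w,\qquad j\le l<j+r .
\end{equation}
For $0\le\tau\le b$ we have $|e^{\tau p}\fn(bp-\nu)|\lesssim e^{\tau m/b}$ on $|\im p|\le\epsilon_0$. So these functions have exponential growth, and Lemma \ref{lem:kernel} gives
\begin{equation}\label{eq:modelbound}
|\tilde\psi_l^\omega(z)|\lesssim\exp\big(\re g_l(z_1)-\re g_j(w_1)+(\tau_l-\tau_j)m/b-\epsilon|z-w|\big).
\end{equation}
By \eqref{eq:rec}, $E_l^\omega\psi_{l-1}^\omega=\psi_l^\omega$ for $j<l<j+r$. Since $e^{bp}\fn(bp-\nu)=e^\nu(1-\fn(bp-\nu))$, the right-hand side of \eqref{eq:model} for $l=j+r$ equals $-e^\mu(\phi_w+\psi_j^\omega)$. Therefore
\begin{equation}\label{eq:modeleq}
E_l^\omega\psi_{l-1}^\omega-\psi_l^\omega=([\phi_w]_j)_l\qquad\text{for all }l .
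\end{equation}
For $l\in I$ this holds pointwise. For $l\notin I$ it holds when tested against a polynomial multiple of a coherent state, by a shift of the contour through $\i\beta_l$.

\subsection{Weights and gluing}

Let $\Lambda_0$ be the continuous function on $\partial\Pi$ which vanishes at a chosen vertex, is affine on each side, and increases by $2S^\sigma(\theta-\gamma^\sigma)$ when the side $\sigma$ is traversed clockwise. It exists by the definition \eqref{eq:C} of $\theta$. Define $\Lambda_j$ on $\partial\Pi$ by $\Lambda_j-\Lambda_{j-1}=H_j$. Let $\delta>0$ be small, and write $z^*=z/H(z)$. For $H(z)\ge m/2$ put
\[
K_j(z)=m\Lambda_j(z^*)+\delta\min(H(z)-m,m)\big(\Lambda_j(z^*)-j/r\big).
\]
For $H(z)\le m/2$ let $K_j$ be affine along rays, with $K_j(0)=jm/r$. Then $K_{j+r}=K_j+m$, and $K_j=O(m)$ for $0\le j\le r$. The following properties are read off from the definition, with constants independent of $\delta$.
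\begin{itemize}
\item[(K1)] $K_j$ is Lipschitz with constant $O(t)$. On $\{H\ge m/2\}$, its derivative in a direction making an angle $O(\delta)$ with the radial one is $O(\delta t)$.
\item[(K2)] $K_j-K_{j-1}-H_j$ has the sign of $m-H$, and its modulus lies between $\frac\delta{2r}\min(|H-m|,m)$ and $M|H-m|$.
\end{itemize}
Let $L_j=\max(K_j,K_{j-1}+H_j)$. With sums over any period, set
\[
\|\psi\|_K=\sum_j\int e^{-K_j}|\tilde\psi_j|\,\d z,\qquad\|\psi\|_L=\sum_j\int e^{-L_j}|\tilde\psi_j|\,\d z .
\]
For a vertex $v$, let $\Sigma_v$ be the half-strip $\{|x|\le\delta m|v|,\ p>0\}$ in the coordinates of $\omega=v$. For $w$ with $|H(w)-m|\le m/4$, let $\omega(w)=v$ if $w\in\Sigma_v$, and let $\omega(w)=w^*$ if $w$ lies in no half-strip.

\begin{lemma}\label{lem:approx}
Fix $\delta$ small enough. Let $1\le j\le r$, $w\in\r^2$ and $d=|H(w)-m|$. There is $\psi$ in the domain of $\calD$ with
\begin{equation}\label{eq:apA}
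\|\psi\|_K\lesssim e^{-L_j(w)},\qquad\|\calD\psi-[\phi_w]_j\|_L\lesssim e^{-L_j(w)-c\min(d,m)} .
\end{equation}
If $d\le m/4$, there is also one with
\begin{equation}\label{eq:apB}
\|\psi\|_K\lesssim e^{-L_j(w)+Md},\qquad\|\calD\psi-[\phi_w]_j\|_L\lesssim e^{-L_j(w)+Md-cm}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Inside the polygon.} If $H(w)\le m$, then $L_l(w)=K_l(w)$ for all $l$. Take $\psi=-[\phi_w]_j$. The error is $-[E_{j+1}\phi_w]_{j+1}$, and its norm is $\lesssim e^{H_{j+1}(w)-K_{j+1}(w)}$ by \eqref{eq:coh}. So \eqref{eq:apA} follows from (K2).

\emph{Truncation.} Let $H(w)\ge3m/4$, and let $\Omega$ be the disc with centre $w$ and radius $R=\delta^2|w|$. Note that $R\gtrsim m$. Suppose that a family $\psi$ of exponential growth satisfies, over one period, $|\tilde\psi_l(z)|\lesssim e^{M(|z|+|w|)}$ for all $z$, and that for some $\Gamma\ge1$
\begin{equation}\label{eq:star}
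|\tilde\psi_l(z)|\lesssim\Gamma\exp\big(K_l(z)-L_j(w)-\epsilon|z-w|/2\big),\qquad z\in\Omega .
\end{equation}
Its truncation $\psi_l^\circ=\frac1{2\pi}\int_\Omega\tilde\psi_l(z)\phi_z\,\d z$ is in the domain of $\calD$. By \eqref{eq:coh} and (K1), $\psi^\circ$ satisfies \eqref{eq:star} for all $z$, and so does $\calD\psi^\circ$ with $L_l$ in place of $K_l$. Hence $\|\psi^\circ\|_K\lesssim\Gamma e^{-L_j(w)}$, and the region $|z-w|\ge R/2$ contributes $O(\Gamma e^{-L_j(w)-cm})$ to $\|\calD\psi^\circ-[\phi_w]_j\|_L$. For $|z-w|\le3R/4$ we have $\tilde\psi_l^\circ(z)-\tilde\psi_l(z)=O(e^{-c|w|^2})$, while all weights there are $e^{O(|w|)}$. So on $|z-w|\le R/2$ the error may be computed from $\psi$ itself, with $E_l$ acting on $\phi_z$.

\emph{Outside the polygon.} Let $H(w)\ge m$, so that $L_j(w)=K_{j-1}(w)+H_j(w)$. If $w$ makes an angle at most $\delta$ with the line $u_j\cdot z=0$, we truncate $[f_j\phi_w]_{j-1}$. With $u_j$ horizontal, $\partial_pK_{j-1}=O(\delta)$ on $\Omega$ by (K1). So \eqref{eq:f} gives \eqref{eq:star} with $\Gamma=1$, and the $j$-th equation is solved exactly before truncation. Otherwise we truncate $[e^{-\hat h_j^\sigma}\phi_w]_{j-1}$, where $\sigma_j=\sgn(u_j\cdot w)$. Now \eqref{eq:star} follows from \eqref{eq:coh}. The error in the $j$-th equation is $e^{-2\sigma_j\hat u_j}\phi_w$, and $|u_j\cdot w|\ge cm$. In both cases the only other error is the term $-\psi_{j-1}$ in equation $j-1$. By (K2), and after decreasing $c$,
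\[
L_{j-1}(z)-K_{j-1}(z)\ge c\min((H(z)-m)_+,m)\ge c\min(d,m)-\epsilon|z-w|/4 .
\]
This proves \eqref{eq:apA}.

\emph{Near the boundary.} Let $d\le m/4$. We truncate $\psi^\omega$ with $\omega=\omega(w)$. For $z=(x,p)\in\Omega$ with $\pm x\ge0$, the point $z^\#=(x,(m-a^\pm x)/b)$ lies on $m\,\partial\Pi$. By \eqref{eq:side}, $K_0(z^\#)$ has slope $(\theta-\gamma^{\sigma^\pm})/b$ in $x$. Also $K_l(z^\#)-K_{l-1}(z^\#)=H_l(z^\#)$. By \eqref{eq:gpm} and the recursion, the functions $\re g_l^\pm(x)+\tau_lm/b$ have the same two properties. Hence, by Lemma \ref{lem:g} and continuity at $x=0$,
\[
K_l(z^\#)=\re g_l(x)+\tau_lm/b+\text{const}+O(1),
\]
with a constant independent of $l$ and $x$. Since $|z-z^\#|=|H(z)-m|/b$, property (K1) gives
\[
|K_l(z)-K_l(z^\#)|\le M\delta|H(z)-m|\le M\delta(d+M|z-w|),
\]
with $M$ independent of $\delta$. For small $\delta$, \eqref{eq:modelbound} and (K2) therefore give \eqref{eq:star} with $\Gamma=e^{Md}$. By \eqref{eq:modeleq}, the error in equation $l$ is $(E_l-E_l^\omega)\psi_{l-1}^\omega$. It vanishes for $l\in I$. For $l\notin I$, the operator $E_l-E_l^\omega$ is the exponential of a linear form equal to $H_l(z)-2|u_l\cdot z|$ on $\Omega$, and $|u_l\cdot z|\ge cm$ there. This proves \eqref{eq:apB}.
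\end{proof}

The next estimate is our substitute for positivity.

\begin{proposition}\label{prop:inverse}
For large $m$ we have $\Xi(\mu)\ne0$, and for all $\psi$ in the domain of $\calD$, all $j$ and all $\chi\in L^2$,
\begin{equation}\label{eq:apriori}
|\la\chi,\psi_j\ra|\lesssim\sup_z\big(e^{K_j(z)}|\tilde\chi(z)|\big)\,\|\calD\psi\|_L .
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{eq:apA} when $d$ exceeds a large constant and \eqref{eq:apB} otherwise. For every $j$ and $w$ we get $\psi$ with
\[
\|\psi\|_K\le Me^{-L_j(w)},\qquad\|\calD\psi-[\phi_w]_j\|_L\le\tfrac12e^{-L_j(w)} .
\]
Identify $\psi$ with its entries $0,\dots,r-1$, and $\calD\psi$ with its entries $1,\dots,r$. Then $\calD$ is $\operatorname{diag}(E_1,\dots,E_r)$ plus a bounded operator. Suppose that $\calD^*\vartheta=\chi$ in $(L^2)^r$, and put
\[
X=\sup_{j,w}e^{L_j(w)}|\tilde\vartheta_j(w)|,\qquad X_0=\sup_{j,z}e^{K_j(z)}|\tilde\chi_j(z)| .
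\]
Here $X<\infty$, since $|\tilde\vartheta_j(w)|\le\|f_j\phi_w\|\,\|E_j\vartheta_j\|$, while $\|f_j\phi_w\|\lesssim e^{-H_j(w)}$ and $L_j\le H_j+Mm$. Pairing $\vartheta$ with $\calD\psi$, for the above $\psi$, gives $X\le MX_0+X/2$. Thus $X\le2MX_0$, and $\calD^*$ is injective.

If $\Xi(\mu)=0$, there is $\vartheta_0\ne0$ with $(1+e^{\bar\mu}\rho^*)\vartheta_0=0$. Then $\vartheta_j=f_j\cdots f_1\vartheta_0$, $1\le j\le r$, is a non-zero element of the kernel of $\calD^*$, which is impossible. So $\calD$ and $\calD^*$ are invertible, and $|\la\chi,\psi\ra|=|\la\vartheta,\calD\psi\ra|\le X\|\calD\psi\|_L$ proves \eqref{eq:apriori}.
\end{proof}

Fix $j$. Let $\varphi$ be one of the two functions $1$ and $\varphi_j(y)=yV_j'(y)$, and let $\varphi^\omega$ be $1$ or $\sx W_j'(\sx)+\beta_j\sfp$ accordingly. Write $\la T\ra_w=\la\phi_w,T\phi_w\ra$ and define
\[
\Q(w)=\la\varphi(\hat u_j)\phi_w,\calN_j\phi_w\ra,\qquad
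\Q^\omega(w)=\la\varphi^\omega\phi_w,e^{g_j}\fn(b\sfp-\nu)e^{-g_j}\phi_w\ra .
\]

\begin{proposition}\label{prop:local}
There is $\delta_0\in(0,1/4)$ such that
\[
\Q(w)=\begin{cases}
\la\varphi(\hat u_j)\ra_w+O(e^{-cm}),&\text{if }H(w)\le(1-\delta_0)m,\\
\Q^{\omega(w)}(w)+O(e^{-cm}),&\text{if }|H(w)-m|\le\delta_0m,\\
O(e^{-cH(w)}),&\text{if }H(w)\ge(1+\delta_0)m .
\end{cases}
\]
\end{proposition}

\begin{proof}
Choose $\delta_0$ so that $M\delta_0\le c/2$ for the constants in \eqref{eq:apB} and its proof. Let $\calD\psi=[\phi_w]_j$ and $\chi=\varphi(\hat u_j)E_j\phi_w$. By \eqref{eq:solution},
\[
\la\varphi(\hat u_j)\ra_w-\Q(w)=\la\chi,\psi_{j-1}\ra .
\]
The operator $\varphi(\hat u_j)E_j$ is the sum over $\sigma_j=\pm1$ of $e^{\hat h_j^\sigma}$, or of $\hat h_j^\sigma e^{\hat h_j^\sigma}$. So $\tilde\chi$ has Gaussian decay away from $w$, and $\sup e^{K_{j-1}}|\tilde\chi|\lesssim(1+H(w))e^{L_j(w)}$. By \eqref{eq:apriori}, we may replace $\psi$ by the family constructed in Lemma \ref{lem:approx}, and then undo the truncation, at the cost of $O((1+H(w))e^{-cm})$.

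To this accuracy $\la\chi,\psi_{j-1}\ra$ equals $0$ in the first region and $\la\varphi(\hat u_j)\ra_w$ in the third. In the second we may replace $\chi$ by $E_j^\omega\varphi^\omega\phi_w$, as at the end of the proof of Lemma \ref{lem:approx}. Then \eqref{eq:modeleq} gives the value $\la\varphi^\omega\ra_w-\Q^\omega(w)$, and $\la\varphi^\omega\ra_w=\la\varphi(\hat u_j)\ra_w+O(e^{-cm})$.

This proves the claim on any region where $H(w)/m$ is bounded. For the rest, write $\calN_j\phi_w=e^\mu(1-\calN_j)\rho_j\phi_w$. Then \eqref{eq:rho}, \eqref{eq:solution} and \eqref{eq:apriori} give $|\Q(w)|\lesssim(1+H(w))e^{Mm-cH(w)}$, which suffices when $H(w)/m$ is large.
\end{proof}

\section{Computation of the constants}\label{sec:const}

Differentiating the determinant gives
\begin{equation}\label{eq:derivs}
\partial_\mu\log\Xi=\Tr\calN_r,\qquad t\partial_t\log\Xi=-\sum_{j=1}^r\Tr\big[\varphi_j(\hat u_j)\calN_j\big].
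\end{equation}
The last operators are of trace class, since $\hat u_j$ can be commuted through $\rho_j$ until it meets $f_j$. By \eqref{eq:coh}, each trace equals $\frac1{2\pi}\int\Q$ for the corresponding $j$ and $\varphi$.

\subsection{Reduction to sides and vertices}

From \eqref{eq:localized} and the exponential tails of $\fn$ we get, in the coordinates of $\omega$,
\begin{equation}\label{eq:tails}
\Q^\omega(z)-{\bf 1}_{\{bp+W(x)<m\}}\la\varphi^\omega\ra_z=O\big((1+H(z))e^{-c|bp+W(x)-m|}\big).
\end{equation}
For $\sigma=\sigma^\pm$, let $\Q^\sigma$ be defined like $\Q^\omega$, with $g_j^\pm$ in place of $g_j$ and with $1$ or $\hat h_j^\sigma$ in place of $\varphi^\omega$. It obeys the analogue of \eqref{eq:tails}, and it equals $\Q^\omega$ when $\omega$ is not a vertex.

We can compute $\Q^\sigma$. By \eqref{eq:gpm}, the operator in its definition is $e^{\lambda\sx}\fn(\hat h^\sigma-\nu)e^{-\lambda\sx}$ with $\lambda=(\theta-\gamma_j^\sigma)/b$. The matrix element is entire in $\lambda$, and for imaginary $\lambda$ the conjugation adds $\i b\lambda$ to $\hat h^\sigma$. Let $\bar\fn$ be the entire function obtained by convolving $\fn$ with the centred normal density of variance $|h^\sigma|^2/2$. Put $\nu_j^\sigma=\nu+\i(\gamma_j^\sigma-\theta)$ and $y=h^\sigma\cdot z-\nu_j^\sigma$. Gaussian integration by parts gives
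\begin{equation}\label{eq:Qside}
\Q^\sigma(z)=\begin{cases}\bar\fn(y),&\text{if }\varphi=1,\\
(h_j^\sigma\cdot z)\,\bar\fn(y)+\frac12(h_j^\sigma\cdot h^\sigma+\i\,h_j^\sigma\wedge h^\sigma)\,\bar\fn'(y),&\text{if }\varphi=\varphi_j .\end{cases}
\end{equation}
In particular, $\Q^\sigma$ depends only on the side. Its integral over the cone $\mathcal C^\sigma$ spanned by the side is found from
\begin{equation}\label{eq:Somm}
\begin{gathered}
\int_{\mathcal C^\sigma}F(h^\sigma\cdot z)\,\d z=2S^\sigma\int_0^\infty sF(s)\,\d s,\\
\int_0^\infty s^k\,\bar\fn(s-\nu_j^\sigma)\,\d s=\frac{\mathbb E(\nu_j^\sigma+\xi)^{k+1}}{k+1}+O(e^{-cm}),
\end{gathered}
\end{equation}
where $\xi$ has the even density $-\bar\fn'$, of variance $\pi^2/3+|h^\sigma|^2/2$.

For a vertex $v$, define in its coordinates
\[
D^v(x)=\int_\r\big(\Q^v(x,p)-{\bf 1}_{\{p<0\}}\la\varphi^v\ra_{(x,p)}\big)\d p,
\]
and define $D^{v,\pm}$ from $\Q^{\sigma^\pm}$ in the same way. Let $Y_j=\nu/b-\i g_j'$. By \eqref{eq:gpm}, its asymptotes are $Y_j^\pm=(\nu_j^{\sigma^\pm}-a^\pm x)/b$. We abbreviate $\la\cdot\ra_{(x,0)}$ to $\la\cdot\ra_x$. On functions of $\sx$, this is smoothing by the normal law of variance $1/2$. Conjugation by $e^{\i p\sx}$ replaces $\phi_{(x,p)}$ by $\phi_{(x,0)}$ and $\sfp$ by $\sfp+p$. Next,
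\[
\int_\r\big(\fn(b(p-y))-{\bf 1}_{\{p<0\}}\big)\d p=y,\qquad
\int_\r p\big(\fn(b(p-y))-{\bf 1}_{\{p<0\}}\big)\d p=\frac{y^2}2+\frac{\pi^2}{6b^2}.
\]
We use these with $y=\nu/b-\sfp$, which is justified by \eqref{eq:localized}. Since $e^{g_j}(\nu/b-\sfp)e^{-g_j}=Y_j-\sfp$, we find that $D^v(x)=\la Y_j\ra_x$ if $\varphi=1$, while for $\varphi=\varphi_j$
\begin{align}
D^v(x)&=\Big\la\varphi^v(Y_j-\sfp)+\frac{\beta_j}2(Y_j-\sfp)^2\Big\ra_x+\frac{\pi^2\beta_j}{6b^2}\nonumber\\
&=\Big\la F_j-\frac{\i\beta_j}2Y_j'-\frac\i2(xW_j')'\Big\ra_x+\beta_j\Big(\frac{\pi^2}{6b^2}-\frac14\Big),\qquad
F_j=xW_j'Y_j+\frac{\beta_j}2Y_j^2 .\label{eq:D}
\end{align}
The same formulas hold for $D^{v,\pm}$, with $Y_j$ and $W_j$ replaced by their asymptotes.

\begin{lemma}\label{lem:decomp}
We have
\[
\int_{\r^2}\Q=\sum_\sigma\int_{\mathcal C^\sigma}\Q^\sigma+\sum_v\int_\r\big(D^v(x)-D^{v,\sgn x}(x)\big)\d x+O(t^{-M}e^{-cm}).
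\]
\end{lemma}

\begin{proof}
We claim that, with $\pm=\sgn x$ in the coordinates of $v$,
\[
\Q=\sum_\sigma{\bf 1}_{\mathcal C^\sigma}\Q^\sigma+\sum_v{\bf 1}_{\Sigma_v}\big(\Q^v-\Q^{\sigma^\pm}\big)+O(e^{-c(m+H)}).
\]
On $\{H\ge(1-\delta_0)m\}$ the half-strips are disjoint, and each lies in the two adjacent cones. There the claim follows from Proposition \ref{prop:local} and \eqref{eq:tails}. On $\{H\le(1-\delta_0)m\}$ we have $bp+W(x)\le H+O(1)$ and $h^\sigma\cdot z\le H$, so \eqref{eq:tails} applies to every term. For $\varphi=1$ both sides are $1+O(e^{-cm})$. For $\varphi=\varphi_j$, to the same accuracy, the first sum is $H_j$, and $\Q^v-\Q^{\sigma^\pm}$ is $\la\varphi_j(\hat u_j)\ra_z-H_j(z)$ if $j\in I_v$ and $0$ otherwise. The last difference is $O(e^{-|u_j\cdot z|})$, hence $O(e^{-cm})$ outside the two half-strips with $j\in I_v$. This proves the claim.

Now integrate. By \eqref{eq:tails}, $\int_0^\infty\Q^v\d p=D^v(x)+O(t^{-1}e^{-cm})$ for $|x|\le\delta m|v|$, and likewise for $\Q^{\sigma^\pm}$. By the formulas for $D^v$ and Lemma \ref{lem:g}, the integral of $D^v-D^{v,\sgn x}$ over $|x|>\delta m|v|$ is $O(t^{-M}e^{-cm})$.
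\end{proof}

We need two rules for the vertex integrals. If $F$ approaches polynomials $F^\pm$ exponentially fast as $x\to\pm\infty$, put $\fp\int F=\int_\r(F-F^{\sgn x})\d x$. If the degrees are at most two, then
\begin{equation}\label{eq:smooth}
\int_\r\big(\la F\ra_x-\la F^{\sgn x}\ra_x\big)\d x=\fp\int F+\frac14(F^+-F^-)'(0).
\end{equation}
Indeed, smoothing preserves the integral of an integrable function, and the cases $F=x^k{\bf 1}_{\{x>0\}}$, $k\le2$, are immediate. Next, let $F(x)=\frac1{2\pi}\pv\int F^\sharp(\xi)e^{\i\xi x}\d\xi$, where $F^\sharp$ decays exponentially in a strip around $\r$ and is analytic there except for a pole at $0$. For functions of this kind,
\begin{equation}\label{eq:Parseval}
\fp\int F=[\xi^0]F^\sharp,\qquad\fp\int F_1F_2=\frac1{2\pi}\pv\int F_1^\sharp(\xi)F_2^\sharp(-\xi)\,\d\xi,
\end{equation}
where $[\xi^0]$ is the constant Laurent coefficient. To see this, note that the principal part of $F^\sharp$ is the transform of $F^+(x)\sgn x$, and that the rest is the Fourier transform of an exponentially decaying function. The product of two principal parts contributes zero to both sides of the second identity. The other terms agree by Plancherel's theorem on the two lines.

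\subsection{The constants $C$, $\theta$ and $B$}

Take $\varphi=1$ and $j=r$. By \eqref{eq:Somm}, the side $\sigma$ contributes
\[
S^\sigma\Big((\nu+\i(\gamma^\sigma-\theta))^2+\frac{\pi^2}3+\frac{|h^\sigma|^2}2\Big)
\]
to Lemma \ref{lem:decomp}. By \eqref{eq:smooth}, the vertex $v$ contributes $\fp\int Y_r-(a^+-a^-)/4b$. Since $a^\pm/b=h^{\sigma^\pm}\wedge v$, formula \eqref{eq:side} gives
\[
\sum_v\frac{a^+-a^-}{4b}=\frac14\sum_\sigma h^\sigma\wedge(v-v')=\frac12\sum_\sigma S^\sigma|h^\sigma|^2,
\]
so these terms cancel. By \eqref{eq:G} and \eqref{eq:Parseval}, and since $\tau_l=bs_{vl}$,
\[
\fp\int Y_r=-\sum_{l\in I_v}[\xi^0]\,U_l^\sharp G_{b-\tau_l}
=\sum_{l\in I_v}\Big[\alpha_lb\Big(s_{vl}^2-s_{vl}+\frac16\Big)-\frac{\pi^2}{12\alpha_lb}\Big].
\]
Here $\alpha_lb=\pi\kappa_{vl}/2$. Thus $\partial_\mu\log\Xi=C\nu^2+B+O(t^{-M}e^{-cm})$. Integrating the error from $+\infty$, we obtain a constant $A=A_t$ such that
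\begin{equation}\label{eq:uniform}
\log\Xi(\nu-\i\theta)=\frac C3\nu^3+B\nu+A_t+O(t^{-M}e^{-cm}).
\end{equation}
This proves \eqref{eq:main}.

\subsection{The derivative of $\re A$}

Take $\varphi=\varphi_j$ and sum over $j$. By \eqref{eq:derivs} and Lemma \ref{lem:decomp},
\[
t\partial_t\log\Xi(\mu)=-\frac1{2\pi}R_t(\nu)+O(t^{-M}e^{-cm}),
\]
where $R_t$ is a polynomial with coefficients continuous in $t$. We integrate this over a short interval of $t$ at fixed $\mu$ and compare with \eqref{eq:uniform}. Letting $\re\mu\to\infty$ gives an identity between polynomials in $\mu$, modulo $2\pi\i$. Since $C\nu^3/3+B\nu$ is imaginary for imaginary $\nu$, its real part at $\mu=-\i\theta$ yields
\begin{equation}\label{eq:dA}
t\partial_t\re A_t=-\frac1{2\pi}\re R_t(0).
\end{equation}

We compute $\re R_t(0)$, noting that every $\nu_j^\sigma$ is imaginary at $\nu=0$. By \eqref{eq:Somm}, the terms of \eqref{eq:Qside} with real coefficients give odd real polynomials in $\nu_j^\sigma$, so they do not contribute. By \eqref{eq:side}, the remaining term gives
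\begin{equation}\label{eq:junk}
S^\sigma(h_j^\sigma\wedge h^\sigma)(\gamma_j^\sigma-\theta)=\tfrac12\big(H_j(v')-H_j(v)\big)(\gamma_j^\sigma-\theta).
\end{equation}
In \eqref{eq:D}, the constant cancels against $D^{v,\pm}$, and the term $-\frac\i2(xW_j')'$ is imaginary. The term $-\frac\i2\beta_jY_j'$ gives
\[
-\frac{\i\beta_j}2\big(Y_j^+(0)-Y_j^-(0)\big)=\tfrac12H_j(v)\big(\gamma_j^{\sigma^+}-\gamma_j^{\sigma^-}\big).
\]
Its sum over the vertices cancels the sum of \eqref{eq:junk} over the sides, by summation by parts. Finally, $(F_j^\pm)'(0)$ is a real multiple of $\nu_j^{\sigma^\pm}$. So \eqref{eq:smooth} leaves
\[
\re R_t(0)=\sum_v\sum_{j=1}^r\re\,\fp\int F_j\Big|_{\nu=0}.
\]

Fix $v$. At $\nu=0$ we have $Y_j=Y_j^{(0)}+Y_j^{(1)}$ with $Y_j^{(k)}=-\i(g_j^{(k)})'$, and $xW_j'=xU_j'+a_jx$. The involution $F(x)\mapsto\overline{F(-x)}$ fixes $Y_j^{(0)}$ and $xU_j'$, and it changes the sign of the polynomials $Y_j^{(1)}$ and $a_jx$. Hence mixed products have imaginary finite parts, and products of polynomials have finite part zero. We may therefore replace $F_j$ by $xU_j'Y_j^{(0)}+\frac12\beta_j(Y_j^{(0)})^2$.

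The transform of $xU_j'$ is $t\partial_tU_j^\sharp$, and that of $Y_j^{(0)}$ is $-\sum_lU_l^\sharp G_{\tau_j-\tau_l}$. Extend $G_\tau$ periodically in $\tau$, so that $G_\tau(-\xi)=G_{-\tau}(\xi)$ for $\tau\notin b\mathbb Z$. For $l,l'\in I_v$, the product $G_{\tau-\tau_l}(\xi)G_{\tau-\tau_{l'}}(-\xi)$ is constant on each interval $\tau_{j-1}<\tau<\tau_j$. The sum over $j$ with weights $\beta_j$ is thus a convolution on $\r/b\mathbb Z$, and
\[
\int_0^bG_{\tau-\tau'}(\xi)G_{\tau'}(\xi)\,\d\tau'=\frac{\xi^2e^{\tau\xi}\big(\tau+(b-\tau)e^{b\xi}\big)}{(e^{b\xi}-1)^2}=-t\partial_tG_\tau(\xi),
\]
where both $\tau$ and $b$ are proportional to $t$. Since $U_l^\sharp$ is even, only the even part of $G$ matters in \eqref{eq:Parseval}, namely
\[
\mathcal G_{ll'}(\xi)=\frac{\xi\cosh((|\tau_l-\tau_{l'}|-b/2)\xi)}{2\sinh(b\xi/2)} .
\]
We obtain
\begin{align*}
\sum_{j=1}^r\re\,\fp\int F_j\Big|_{\nu=0}
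&=-\frac1{2\pi}\sum_{l,l'\in I_v}\pv\int\Big[(t\partial_tU_{l'}^\sharp)U_l^\sharp\,\mathcal G_{ll'}+\frac12U_l^\sharp U_{l'}^\sharp\,t\partial_t\mathcal G_{ll'}\Big]\d\xi\\
&=-2\pi\,t\partial_t\sum_{l,l'\in I_v}\frac1{8\pi^2}\pv\int U_l^\sharp U_{l'}^\sharp\,\mathcal G_{ll'}\,\d\xi .
\end{align*}
After the substitution $\xi\mapsto\xi/b$, the last summand is $\calA(\kappa_{vl},\kappa_{vl'},|s_{vl}-s_{vl'}|)$. By \eqref{eq:dA}, the left-hand side of \eqref{eq:A} exceeds the right-hand side by a constant $c_*$ independent of $t\in(0,1]$.

\subsection{The limit $t\to0$}

It remains to show that $c_*=0$. In this subsection $t$ is small, $\mu$ is any real number, and $\sigma$ runs over all of $\{\pm1\}^r$.

By \eqref{eq:f}, each $f_j$ preserves the dense space of functions with $\tilde\psi(z)=O(e^{-\epsilon_0|z|/2})$. For small $t$, by \eqref{eq:coh}, the operator
\[
\mathcal O=E_r\cdots E_1=\sum_\sigma e^{-\i\gamma^\sigma}e^{\hat h^\sigma}
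\]
is defined on this space, and $\mathcal O\rho=\rho\,\mathcal O=1$ there. Since $|\gamma^\sigma|<\pi/2$, it follows that $\re\la\psi,\rho\psi\ra\ge0$ for all $\psi\in L^2$. Hence $\Xi(\mu)\neq0$ and $\|\calN_r\|\le2$.

Fix $z$ and let
\[
o(z)=\sum_\sigma e^{h^\sigma\cdot z},\qquad\fn_0(z)=\frac{e^\mu}{o(z)+e^\mu},\qquad
T=\sum_\sigma\frac{e^{h^\sigma\cdot z}}{o(z)+e^\mu}\big(e^{-\i\gamma^\sigma}e^{\hat h^\sigma-h^\sigma\cdot z}-1\big).
\]
On linear combinations of coherent states we have $\calN_r(1+T)=\fn_0(z)$, and therefore
\[
\calN_r=\fn_0(z)(1-T+T^2)-\calN_rT^3 .
\]
As $h^\sigma=O(t)$ and $\gamma^\sigma=O(t^2)$, Taylor's formula gives $\|T^3\phi_z\|=O(t^3)$ and
\[
\re\la T\ra_z=\frac{\nabla^2o}{4(o+e^\mu)}+O(t^3),\qquad
\la T^2\ra_z=\frac{|\nabla o|^2}{2(o+e^\mu)^2}+O(t^3),
\]
uniformly in $z$ and $\mu$, where $\nabla^2$ is the Laplacian. Thus
\[
\re\la\calN_r\ra_z-\fn_0-\tfrac14\nabla^2\fn_0=O(t^3).
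\]
Each term on the left is also $O(e^{\mu-cH(z)})$, the first one by \eqref{eq:rho}. We integrate in $z$, which removes the Laplacian, and then in $\mu$ from $-\infty$. Since $\fn_0$ depends on $t$ only through $tz$, there is a function $J$, independent of $t$, such that for $\mu\ge0$
\[
\log|\Xi(\mu)|=t^{-2}J(\mu)+O\big(t(\mu+|\log t|)^3\big).
\]

On the other hand, $\theta=O(t^2)$, so \eqref{eq:uniform} applies to real $\mu$. The constant $C$ is proportional to $t^{-2}$, and $B-C\theta^2$ is a multiple of $t^{-2}$ plus $O(t^2)$. The latter is also true of the right-hand side of \eqref{eq:A}: substitute $\xi\mapsto t^2\xi$ and use
\[
\frac{\cosh(t^2(s-\frac12)\xi)}{\sinh(t^2\xi/2)}=\frac2{t^2\xi}+O(t^2|\xi|).
\]
So there is a polynomial $P_0$, independent of $t$, such that for large $\mu$
\[
\log|\Xi(\mu)|=t^{-2}P_0(\mu)+c_*+O(t^2\mu+t^{-M}e^{-c\mu}).
\]
Take $\mu=(\log t)^2$ and let $t\to0$. The two expansions give $t^{-2}(J(\mu)-P_0(\mu))\to c_*$. Applied with $t/2$ in place of $t$ and the same $\mu$, they give $4t^{-2}(J(\mu)-P_0(\mu))\to c_*$. Hence $c_*=0$. This proves \eqref{eq:A} and completes the proof of Theorem \ref{thm:main}. \qed

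\begin{thebibliography}{99}

\bibitem{BGGPS} P. Benetti Genolini, F. Gaar, J. P. Gauntlett, J. Park and J. Sparks. Airy functions from quantum M-theory. arXiv:2607.07255.

\bibitem{Tale} N. Bobev, P.-J. De Smet, J. Hong, V. Reys and X. Zhang. An Airy tale at large $N$. arXiv:2502.04606.

\bibitem{BW} W. Bryc and Y. Wang. Dual representations of Laplace transforms of Brownian excursion and generalized meanders. \emph{Statist. Probab. Lett.} 140 (2018), 77--83.

\bibitem{CT} J. M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34 (1973), 251--270.

\bibitem{Folland} G. B. Folland. \emph{Harmonic Analysis in Phase Space}. Princeton University Press, 1989.

\bibitem{FHM} H. Fuji, S. Hirano and S. Moriyama. Summing up all genus free energy of ABJM matrix model. \emph{JHEP} 08 (2011), 001.

\bibitem{GHP} D. R. Gulotta, C. P. Herzog and S. S. Pufu. From necklace quivers to the $F$-theorem, operator counting, and $T(U(N))$. \emph{JHEP} 12 (2011), 077.

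\bibitem{Hanada} M. Hanada, M. Honda, Y. Honma, J. Nishimura, S. Shiba and Y. Yoshida. Numerical studies of the ABJM theory for arbitrary $N$ at arbitrary coupling constant. \emph{JHEP} 05 (2012), 121.

\bibitem{HKPT} C. P. Herzog, I. R. Klebanov, S. S. Pufu and T. Tesileanu. Multi-matrix models and tri-Sasaki Einstein spaces. \emph{Phys. Rev. D} 83 (2011), 046001.

\bibitem{Hong} J. Hong. Constants in sequences of M2-brane partition functions. arXiv:2608.04204.

\bibitem{HKP} K. Hristov, N. Kubo and Y. Pang. $S^3$ partition functions and equivariant CY$_4$/CY$_3$ correspondence from quantum curves. arXiv:2603.19159.

\bibitem{KWY} A. Kapustin, B. Willett and I. Yaakov. Exact results for Wilson loops in superconformal Chern--Simons theories with matter. \emph{JHEP} 03 (2010), 089.

\bibitem{KM} R. Kashaev and M. Mari\~no. Operators from mirror curves and the quantum dilogarithm. arXiv:1501.01014.

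\bibitem{KN} T. Kimura and T. Nosaka. M2-brane matrix models and Fermi gas on affine ABCD quivers. arXiv:2609.20806.

\bibitem{KNP} N. Kubo, T. Nosaka and Y. Pang. Exact large $N$ expansion of $\mathcal N=4$ circular quiver Chern--Simons theories. \emph{Phys. Rev. D} (2025).

\bibitem{KW} A. Kuznetsov and Y. Wang. On the dual representations of Laplace transforms of Markov processes. arXiv preprint, September 2023.

\bibitem{LST} A. Laptev, L. Schimmer and L. A. Takhtajan. Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves. arXiv:1510.00045.

\bibitem{MP} M. Mari\~no and P. Putrov. ABJM theory as a Fermi gas. \emph{J. Stat. Mech.} (2012), P03001.

\bibitem{MS} A. Melin and J. Sj\"ostrand. Determinants of pseudodifferential operators and complex deformations of phase space. \emph{Methods Appl. Anal.} 9 (2002), 177--237.

\bibitem{MN} S. Moriyama and T. Nosaka. Partition functions of superconformal Chern--Simons theories from Fermi gas approach. \emph{JHEP} 11 (2014), 164.

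\bibitem{Nosaka} T. Nosaka. Instanton effects in ABJM theory with general R-charge assignments. arXiv:1512.02862.

\bibitem{Simon} B. Simon. \emph{Trace Ideals and Their Applications}, second edition. American Mathematical Society, 2005.

\end{thebibliography}
\end{document}
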